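# Cardy's formula on every periodic triangulation, and percolation at 1/2 as a test of transience

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that site percolation at p = 1/2 on every doubly periodic planar triangulation satisfies Cardy's formula after a linear change of coordinates. We also prove that a bounded-degree plane triangulation percolates at p = 1/2 if and only if it is transient, which settles a conjecture and a question of Benjamini. Both results come from an exact second-moment identity valid on every triangulation of the sphere.

## 1. Introduction

All triangulations are simple and locally finite. Each vertex is independently black or white with probability 1/2. A *plane triangulation* is a triangulation of the open disc. It is *periodic* if it is drawn in ℝ², locally finitely and with polygonal edges, and is invariant under two independent translations.

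### Previous results

Li [Li1] proved that properly embedded planar graphs of minimum degree seven have infinitely many infinite clusters throughout $(p_c,1-p_c)$. Haslegrave and Panagiotis [HP] had shown that $p_c<1/2$ for these graphs. Glazman, Harel and Zelesko [GHZ] proved that, on every locally finite planar graph and for $p\le 1/2$, the number of infinite clusters is almost surely zero or almost surely infinite. See [Li2] for $p>1/2$.

These results do not say which triangulations percolate at 1/2. Benjamini [Bj] conjectured that every transient bounded-degree plane triangulation does, and asked whether recurrent ones never do. The best result was Peled's [Pe]. It gives the two statements with 1/2 replaced by $1-p_0$ and $p_0$ respectively, for a small universal $p_0$.

Behind Benjamini's conjecture lies the prediction that critical percolation is conformally invariant on every lattice [LPS, Ca]. Smirnov [Sm] proved Cardy's formula on the triangular lattice, and his proof extends to some models built from that lattice [CL, Be2]. Beffara [Be1] posed the problem for periodic triangulations, and Khristoforov and Smirnov [KS] record the extension to other graphs as open. Rotation invariance is known for bond percolation on ℤ² [DKKMO]. To my knowledge, Cardy's formula was open even for the centred square lattice, and box-crossing estimates required symmetry assumptions, as in [KT].

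### New results

A *quad* $D$ is a triangulated closed disc whose boundary is divided, at four distinct vertices, into closed arcs $I_0,I_1,I_2,I_3$ in counterclockwise order. Let $\pi(D)$ be the probability of a black path from $I_1$ to $I_3$. Such a path exists exactly when there is no white path from $I_0$ to $I_2$.

Let $\Omega$ be a Jordan domain with its boundary divided in the same way. Quads $D_n$ in a periodic triangulation *approximate* $\Omega$ if the curves $n^{-1}\partial D_n$, suitably parametrized, converge uniformly to $\partial\Omega$, and the four corners converge.

**Theorem 1 (universality).** For every periodic triangulation $T$ there is an orientation-preserving real-linear isomorphism $\Phi:\mathbb R^2\to\mathbb C$ such that, whenever $D_n\subset T$ approximate $\Omega$,
$$\lim_{n\to\infty}\pi(D_n)=\operatorname{length}\varphi(\Phi I_3).$$
Here $\varphi$ maps $\Phi\Omega$ conformally onto an equilateral triangle of side one, taking $\Phi I_0$, $\Phi I_1$ and $\Phi(I_2\cup I_3)$ to its sides. If $T$ is invariant under a rotation of order at least three, one can take $\Phi(x,y)=x+iy$.

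This is Cardy's formula in Carleson's form.

**Theorem 2.** Let $T$ be a plane triangulation.

(a) If $T$ is recurrent, there is almost surely no infinite cluster.

(b) If its dual graph is transient, there are almost surely infinitely many infinite black clusters.

In particular, if $T$ has bounded degrees, it percolates at 1/2 if and only if it is transient.

Let $\operatorname{Cap}(D)$ be the effective conductance between $I_1$ and $I_3$. It is the minimum of $\mathcal E(f)=\sum_{\{v,w\}\in E(D)}(f(v)-f(w))^2$ over functions with $f=0$ on $I_1$ and $f=1$ on $I_3$.

**Theorem 3.** Every quad satisfies $\pi(D)\le 6\sqrt{\operatorname{Cap}(D)}$.

The proofs use exact colour symmetry, so they do not cover bond or site percolation on ℤ². They also do not settle the square-tiling conjecture of [Bj], which allows unbounded degrees.

### Method

We sum edge weights along cluster perimeters and prove an identity for the second moments of these sums. It bounds the Dirichlet energy of Smirnov's observable on every triangulation, which gives Theorems 2 and 3.

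On a periodic triangulation, the identity bounds the contributions of all scales together. A periodic weight therefore sums to $o(r)$ around a typical perimeter of diameter $r$. We cut large perimeters into smaller ones and deduce that, at large scales, every periodic weight acts as a constant 1-form. Colour switching then becomes the Cauchy–Riemann equation.

Colour switching comes from [ADA, Sm]. Its symmetric-difference form and the observable on edges come from [KS]. The compactness argument and the identification of the limit in Section 6 follow Smirnov. We use the Harris and BK inequalities freely.

## 2. An exact identity

For a directed edge $e$, let $t(e)$ be the face on its right. The third vertex of that face is the *apex* of $e$. The three directed edges with a given right face form a cycle $e,e',e''$.

A *weight* is a real function $a$ on directed edges such that $a(e)+a(e')+a(e'')=0$ for every $e$. No relation is imposed between the two orientations of an edge. Put
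$$(Ra)(e)=a(e'),\qquad \|a\|^2=\sum_e a(e)^2 .$$
Then $1+R+R^2=0$ on weights.

A set of undirected edges is *face-connected* if any two of its members are joined by a chain in the set in which consecutive edges share a face. Let $W$ be a finite white cluster. A *block* of $W$ is a maximal face-connected set $K$ of edges with no endpoint in $W$. Its *perimeter* $\partial K$ consists of the orientations of edges of $K$ whose apex lies in $W$.

Since $W$ is connected, it lies on one side of every cycle of $T-W$, and the other side is triangulated. Hence blocks are the usual maximal 2-connected subgraphs and cut edges of $T-W$. This gives the following facts.

* Two blocks of $W$ share at most one vertex.
* A perimeter $\partial K$ is a simple directed cycle, possibly a single edge traversed both ways. The block $K$ consists of the edges on it or to its left. We also write $K$ for this closed region.
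* A directed cycle is a perimeter exactly when its vertices are black and its apexes lie in one finite white cluster.
* Each directed edge lies on at most one perimeter.

Write $a(\gamma)=\sum_{e\in\gamma}a(e)$. The faces inside a block contribute zero, so
$$a(\partial K)=\sum_{e\text{ an orientation of an edge of }K}a(e).\tag{1}$$
Let $\mu(\gamma)$ be the probability that $\gamma$ is a perimeter, and define
$$Q(a)=\sum_\gamma\mu(\gamma)\,a(\gamma)^2=\sum_{e,f}m(e,f)\,a(e)a(f),$$
where $m(e,f)$ is the probability that $e$ and $f$ lie on the same perimeter.

**Lemma 4.** On a triangulation of the sphere, $m(e',f)=m(e,f')$ whenever $t(e)\ne t(f)$.

*Proof.* Let $\Gamma$ be the cubic dual graph, and put $t=t(e)$ and $u=t(f)$. The duals of the bichromatic edges form an even subgraph $\xi$ of $\Gamma$. Every even subgraph arises from exactly two colourings.

Call a cycle $Z$ of $\Gamma$ *good* if it passes through $t$ and $u$, avoids the dual edges $e^*$ and $f^*$, and $\Gamma-E(Z)$ contains a path from $t$ to $u$. Fix one such path $P_Z$. Since $\Gamma$ is cubic, $P_Z$ starts with $e^*$, ends with $f^*$, and meets $Z$ only at its ends.

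We claim that $e$ and $f$ lie on one perimeter exactly when $e$ has black endpoints and $\xi$ contains a good cycle.

Suppose $e,f\in\partial K$, where $K$ is a block of $W$. The edges from $W$ to the component of $T-W$ containing $K$ form a minimal cut. They are therefore dual to a cycle $Z\subset\xi$. A chain from $e$ to $f$ in $K$ shows that $Z$ is good.

Conversely, suppose $Z\subset\xi$ is good and $e$ is black. The white vertices along $Z$ lie in one cluster $W$, which contains both apexes and stays on one side of $Z$. The edges crossed by $P_Z$ lie on the other side and form a chain from $e$ to $f$. This proves the claim.

Thus $2^{|V|}m(e,f)$ counts the even subgraphs that contain a good cycle. Apply the map $\xi\mapsto\xi\triangle P_Z$. It is a bijection onto the set of subgraphs with these properties:

* the vertices of odd degree are exactly $t$ and $u$;
* $t$ and $u$ are joined by three internally disjoint paths;
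* one of these paths starts with $e^*$ and ends with $f^*$.

Indeed, the other two paths recover $Z$, and hence $\xi$.

By planarity, three disjoint paths leaving $t$ in clockwise order reach $u$ in counterclockwise order. So such a subgraph pairs $e$ with $f'$ if and only if it pairs $e'$ with $f$. ∎

**Proposition 5.** For every weight on a triangulation of the sphere,
$$Q(a)+Q(Ra)+Q(R^2a)=\tfrac38\|a\|^2.\tag{2}$$
In particular, $0\le Q(a)\le\frac38\|a\|^2$.

*Proof.* An edge lies on a perimeter exactly when its endpoints are black and its apex is white. So $m(e,e)=1/8$ and $m(e,e')=0$. Pairs with the same right face therefore contribute $\frac38\|a\|^2$.

Now take two different faces, with successive edges $e_i$ and $f_k$ indexed by ℤ/3. By Lemma 4, $m(e_i,f_k)=g(i+k)$ for some function $g$. These faces contribute
$$\sum_{j,i,k}g(i+k)\,a(e_{i+j})a(f_{k+j})=\Big(\sum_j g(j)\Big)\Big(\sum_i a(e_i)\Big)\Big(\sum_k a(f_k)\Big)=0.\qquad∎$$

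## 3. The observable, and Theorems 2 and 3

Complete a quad $D$ to a triangulation of the sphere by adding a triangle $A_0A_1A_2$. Join $A_0$, $A_1$ and $A_2$ to all vertices of $I_0$, $I_1$ and $I_2\cup I_3$ respectively. Let $u_j$ be the directed edge of the outer face with apex $A_j$, so that $u_j'=u_{j+1}$.

Condition on $A_j$ being white and the other two added vertices being black. Let $K_j$ be the block whose perimeter contains $u_j$, and write $\mathbb P_j,\mathbb E_j$ for this conditional law. For an undirected edge $z$, put
$$H_j(z)=\mathbb P_j(z\in K_j),\qquad F=H_0+\tau H_1+\tau^2H_2,\qquad \tau=e^{2\pi i/3}.$$
The function $H_j$ vanishes on the edges at $A_j$.

Write $\langle a,H\rangle=\sum_e a(e)H(e)$, with the sum over directed edges. By (1),
$$\langle a,H_j\rangle=\mathbb E_j\,a(\partial K_j)=8\sum_e m(u_j,e)\,a(e).\tag{3}$$
If $a$ vanishes on the outer face, Lemma 4 gives $\langle Ra,H_{j+1}\rangle=\langle a,H_j\rangle$. Therefore
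$$\langle Ra,F\rangle=\tau\langle a,F\rangle.\tag{4}$$
Since $1+R+R^2=0$, we also get $\langle a,H_0+H_1+H_2\rangle=0$ for all such $a$. So this sum is constant on each face other than the outer one. Evaluating it at $u_0$ gives $H_0+H_1+H_2=1$.

By (3), Cauchy–Schwarz and (2),
$$\langle a,H_j\rangle^2\le 8\sum_{\gamma\ni u_j}\mu(\gamma)a(\gamma)^2\le3\|a\|^2.\tag{5}$$
Take $a(e)$ to be $H_j(e)$ minus the mean of $H_j$ on $t(e)$. Then $\langle a,H_j\rangle=\|a\|^2$, so $\|a\|^2\le3$. This gives the energy bound
$$\sum_{\text{faces }t}(\operatorname{osc}_tH_j)^2\le6.\tag{6}$$

Let $v\in I_2\cup I_3$. The edge $A_2v$ fails to lie in $K_0$ exactly when a white path in $D$ joins $I_0$ to the part of $I_2\cup I_3$ between $I_1$ and $v$, including $v$. Indeed, such a path cuts $A_2v$ off from $u_0$. If there is none, the edges at $A_2$ form a chain from $A_2v$ to $u_0$. Consequently
$$H_0(A_2v)\ge\pi(D)\quad\text{for }v\in I_2,\quad\text{with equality at the corner }I_2\cap I_3.\tag{7}$$

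**Proof of Theorem 3.** Put $h=\min(H_0,\pi(D))$. For each face $t$, choose a value $h_t$ that $h$ takes on $t$. We can take $h_t=0$ on the faces at $A_0$. By (7), we can take $h_t=\pi(D)$ on the faces joining $A_2$ to an edge of $I_2$.

Let $f=0$ on $I_1$ and $f=1$ on $I_3$, and let $df(e)$ be its increment along $e$. Sum over all directed edges of $D$. Antisymmetry gives $\sum h(e)\,df(e)=0$. On the other hand $\sum h_{t(e)}\,df(e)=\pi(D)$, because each face of $D$ contributes zero, and on the boundary only $I_2$ contributes. By (6),
$$\pi(D)\le\sum_e(\operatorname{osc}_{t(e)}H_0)\,|df(e)|\le\sqrt{18}\,\sqrt{2\mathcal E(f)}.\qquad∎$$

**Proof of Theorem 2.** (a) By [GHZ], it suffices to show that two given vertices $o,x$ almost surely do not lie in distinct infinite black clusters. Choose a cycle $\sigma$ surrounding both, and cycles $\sigma_n$ surrounding $\sigma$ whose interiors exhaust $T$.

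Condition on the black cluster $\mathcal C$ of $o$, and suppose it is infinite. Cut the annulus between $\sigma$ and $\sigma_n$ along a simple crossing path in $\mathcal C$. This gives a quad $D_n$ whose arcs $I_1,I_3$ come from $\sigma,\sigma_n$. Its conductance is at most twice that of the annulus, and so tends to zero by recurrence.

The colours outside $\mathcal C$ and its neighbours are still independent and uniform. A different infinite black cluster through $x$ would cross $D_n$ using only those vertices. This has conditional probability at most $\pi(D_n)$, which tends to zero by Theorem 3.

(b) Subdivide the dual edges at their midpoints. Take a unit flow of finite energy from the midpoint of an edge $z_0$ to infinity. Let $a(e)$ be the flow from the midpoint of $e$ into $t(e)$. Then $a$ is a weight of finite norm. Its values on the two orientations of an edge add up to 1 for $z_0$, and to 0 for every other edge.

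Suppose a finite white cluster contains a cycle with $z_0$ strictly inside. By (1), its block $K$ containing $z_0$ has $a(\partial K)=1$. Apply (2) to a large disc with one vertex coned over its boundary, setting $a=0$ on the new faces. Letting the disc grow shows that the expected number of such clusters is at most $\frac38\|a\|^2$.

If there were almost surely no infinite cluster of either colour, every finite set would be surrounded by a white cycle. There would then be infinitely many such clusters, a contradiction. Colour symmetry and [GHZ] now give (b).

Finally, a bounded-degree triangulation is roughly isometric to its dual. So one is transient exactly when the other is [LP, Chapter 2]. ∎

## 4. Periodic triangulations: small perimeters

From now on $T$ is periodic. After a linear map, its period lattice is ℤ². Distances and diameters are taken in the supremum norm. Constants may depend on $T$ and on the fixed weight, domain and test function. They do not depend on the scales $n,\rho,\eta$ unless this is indicated.

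**Lemma 6.** For every $\kappa\ge1$ there is $c>0$ such that, for large $s$, every axis-parallel rectangle with sides $s$ and $\kappa s$ is crossed lengthwise by a white path with probability at least $c$.

*Proof.* Approximate a slightly longer and thinner rectangle by a quad, with bounded error. Divide one long side into $k$ arcs of diameter $O(\kappa s/k)$. A truncated logarithm of the distance shows that the conductance from each arc to the opposite side is $O(1/\log k)$, for large $k$ and then large $s$.

By Theorem 3 we can fix $k$ so that each arc is joined to the opposite side by a black path with probability at most 1/2. By Harris, none is so joined with probability at least $2^{-k}$. In that case there is a white lengthwise crossing. ∎

We use the following standard consequences.

* **(A)** A large annulus with a fixed ratio of radii contains a white cycle around its centre with probability bounded below.
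* **(B)** There is $\alpha>0$ such that an annulus with radii $1\le s<s'$ contains such cycles of both colours, except with probability $C(s/s')^\alpha$. In particular, all clusters are finite.
* **(C)** Consider black directed paths of diameter at least $s$ that meet a box of side $\kappa s$. The largest size of a family of them that uses no directed edge twice has second moment at most $C_\kappa$.

For (C), note that each path crosses one of boundedly many annuli with radii $s/8$ and $s/4$. By Menger's theorem and bounded degrees, the number crossing a given annulus is at most a constant times the maximal number of vertex-disjoint black crossings. That number has a geometric tail by (A) and BK.

Now let $\mu$ and $Q$ refer to the infinite graph $T$. Exhaustion by coned discs gives
$$Q(b)\le\tfrac38\|b\|^2\quad\text{for every finitely supported weight }b.\tag{8}$$

Let $\mathcal P$ be the finite-dimensional space of periodic weights. For $a\in\mathcal P$, let $|a|^2$ be the sum of its squares over one period. Apply (8) to $a$ restricted to the faces of a large box, and divide by the area. This gives
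$$N(a):=\sum_{\gamma\bmod\mathbb Z^2}\mu(\gamma)a(\gamma)^2\le\tfrac38|a|^2 .$$
The convergence of this series is the key fact. Its tail satisfies
$$N_{\ge s}(a):=\sum_{\gamma\bmod\mathbb Z^2,\ \operatorname{diam}\gamma\ge s}\mu(\gamma)a(\gamma)^2\longrightarrow0\qquad(s\to\infty).\tag{9}$$
Define the *deficit*
$$\Delta(a)=\tfrac38|a|^2-N(a)-N(Ra)-N(R^2a).$$

Let $D_n$ approximate $\Omega$. Let $T_n$ be the completion of $D_n$ from Section 3, and let $\mu_n$ be its perimeter measure. Fix a real $\psi\in C_c^\infty(\Omega)$, a compact neighbourhood $U\subset\Omega$ of its support, and $0<\rho<\operatorname{dist}(U,\partial\Omega)/10$.

Choose a point $x_t$ in each face of $T$, periodically. For $a\in\mathcal P$, define the weight
$$a_n(e)=n^{-1}\psi(x_{t(e)}/n)\,a(e),$$
extended by zero to the added faces. Note that $(Ra)_n=R(a_n)$.

A perimeter of $T_n$ is *large* if it meets $nU$ and its part in $D_n$ has diameter at least $\rho n$. Put
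$$Q_n^\rho(a)=\sum_{\gamma\text{ large}}\mu_n(\gamma)\,a_n(\gamma)^2 .$$

**Lemma 7.** As $n\to\infty$,
$$\Delta(a)\!\int\!\psi^2-C\rho^2-o(1)\ \le\ \sum_{j=0}^2Q_n^\rho(R^ja)\ \le\ \Delta(a)\!\int\!\psi^2+o(1).$$

*Proof.* We have $\|a_n\|^2\to|a|^2\int\psi^2$. By (2), it suffices to show that the perimeters which are not large contribute between $N(a)\int\psi^2-o(1)$ and $N(a)\int\psi^2+C\rho^2+o(1)$.

Let $\gamma$ meet $nU$ and have diameter less than $\rho n$. Let $E$ be the event that a white cycle disjoint from $\gamma$ surrounds it within distance $5\rho n$. Couple the colourings of $T$ and $T_n$ to agree on $D_n$. On $E$, the cycle $\gamma$ is a perimeter in $T$ exactly when it is one in $T_n$.

Given that $\gamma$ is black, being a perimeter is increasing in the set of white vertices. So Harris gives
$$\mathbb P(E)\,\mu(\gamma)\le\mu_n(\gamma)\le\mu(\gamma)/\mathbb P(E).$$
Here $\mathbb P(E)\ge c$ by (A). By (B), $\mathbb P(E)\to1$ uniformly over cycles of diameter less than a fixed $M$. The contribution of those cycles therefore tends to $(N(a)-N_{\ge M}(a))\int\psi^2$.

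Group the remaining cycles into $O(\rho^{-2})$ boxes of side $O(\rho n)$. In a box with centre $x$, write $a_n=n^{-1}\psi(x/n)a+b$, where $\|b\|^2\le C\rho^4$ on that box. By (8), the remaining cycles contribute at most $CN_{\ge M}(a)+C\rho^2$ in total. Let $M\to\infty$. ∎

## 5. Large perimeters

Write $K(\gamma)$ for the block bounded by a perimeter $\gamma$.

**Proposition 8.** There are an infinite set $\mathcal S\subset\mathbb N$ and a linear map $L:\mathcal P\to\mathbb R^2$ with the following property. For all $D_n,\psi,U,\rho$ as above and all $a\in\mathcal P$,
$$\sum_{\gamma\text{ large}}\mu_n(\gamma)\,\Big|a_n(\gamma)-L(a)\cdot\int_{K(\gamma)/n}\nabla\psi\Big|^2\longrightarrow0\qquad(n\to\infty,\ n\in\mathcal S).$$

*Proof.* We write a large block as a signed sum of small random blocks, to which (9) applies.

Fix $0<\eta<10^{-5}\rho$, and put $s=\lfloor\eta n\rfloor$ and $r=1000s$. Call a connected set *long* if its diameter is at least $5s$. Terms $o(1)$ tend to zero as $n\to\infty$ with $\eta$ fixed.

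### Step 1: forcing cycles

A *ring at* $y\in s\mathbb Z^2$ is a cycle that stays within distance $2s$ of $y$ and surrounds all points within distance $1.5s$ of $y$. Rings at neighbouring points of $s\mathbb Z^2$ intersect. A long connected subgraph with a point on or inside a ring meets that ring.

Choose connected vertex sets $J_y$, all translates of one another, containing every vertex within $1.6s$ of $y$ and none beyond $1.7s$. Explore outwards from $J_y$, one vertex at a time, by a translation-invariant rule. First reveal the neighbours of $J_y$, and then the neighbours outside $J_y$ of revealed black vertices.

Let $E_y$ be the event that the exploration stays within $1.9s$ of $y$. It is increasing in the set of white vertices, and $\mathbb P(E_y)\ge c$ by (A). On $E_y$, the outer boundary of the explored set is a white ring with every revealed vertex on or inside it.

To *force* $E_y$ in a given colouring, run the exploration with the following change. Before revealing $v$, let $p$ be the probability that $v$ is white under the uniform law, given $E_y$ and the previous outcomes. By Harris, $p\ge1/2$. If $v$ is black, recolour it white with probability $2p-1$, using independent auxiliary randomness. Leave unrevealed vertices unchanged.

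This is the usual sequential monotone coupling. It has two properties.

* For any input, it only turns vertices white. It produces a white ring at $y$ with every changed vertex on or inside that ring.
* It maps the uniform law to $\mathbb P(\cdot\mid E_y)$. So it multiplies any bound on the density with respect to the uniform law by at most $1/c$.

For $Y\subset s\mathbb Z^2$, let $\mathsf M_Y$ force $E_y$ for all $y\in Y$, treating the 25 residue classes modulo $5s$ in a fixed order. Operations in one class act on disjoint boxes. Hence the output at a vertex depends only on the input, the set $Y$ and the auxiliary randomness within distance $100s$.

Let $\beta$ be obtained from a uniform colouring by forcing *black* rings in this way at all points of $s\mathbb Z^2$. It has no long white cluster, and its law is invariant under $5s\mathbb Z^2$. On any box of side at most $20r$ its density is at most $C$, because only boundedly many operations affect that box.

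### Step 2: pieces

Consider the rectangles $B$ that have corners in $r\mathbb Z^2$, have side lengths in $\{r,2r\}$, and are at distance at most $r$ from $nU$. There are $O(\eta^{-2})$ of them. Put $\varepsilon_B=1$ if $B$ is a square and $\varepsilon_B=-1$ otherwise.

Let $x_B$ be the lower left corner of $B$, and let $B[k]$ be the $kr$-neighbourhood of $B$. Put
$$Y_B=s\mathbb Z^2\cap(B[3]\setminus B).$$

Suppose a colouring has a white ring at every point of $Y_B$. All these rings lie in one white cluster $W_B$. The *pieces* of the colouring are the long blocks of $W_B$ that meet $B[1]$. They avoid the rings, so they lie within distance $s$ of $B$. They depend only on the colouring of $B[4]$, since a path from $B[2]$ that leaves $B[3]$ meets a ring. A colouring that lacks one of the rings has no pieces.

Call a vertex set $W$ of $T_n$ *large* if, as a white cluster, it has a large perimeter. Such a set is not contained in the $\rho n/4$-neighbourhood of any $B$.

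For $W$ large or empty, define a colouring $\omega^W$ as follows. It is white on $W$. It is black on the neighbours of $W$ and on the added vertices not in $W$. Elsewhere it equals $\beta$. Put
$$\omega^{W,B}=\mathsf M_{Y_B}(\omega^W),$$
using the same auxiliary randomness for all $B$, independent of $\beta$. Let $\Pi(W,B)$ be the set of pieces of $\omega^{W,B}$.

If $W$ meets $B[2]$, then it meets a ring, so $W\subset W_B$. In all cases, therefore, each piece avoids $W$ and lies in a single block of $W$.

### Step 3: inclusion–exclusion

Let $K$ be a block of $W$ with a large perimeter. We claim that, for every edge $z\subset nU$,
$$\mathbf 1_K(z)=\sum_B\varepsilon_B\sum_{K'\in\Pi(W,B),\ K'\subset K}\mathbf 1_{K'}(z).\tag{10}$$
We may assume that $z\in K$. The inner sum is then the indicator $f_B$ that $z$ lies in a piece.

Let $\lambda(\omega)$ be the indicator that $z$ belongs to a long face-connected set of edges with no endpoint in a long white cluster of $\omega$. It depends only on the colours within $20s$ of $z$.

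A long white cluster of $\omega^{W,B}$ that contains a vertex changed by $\mathsf M_{Y_B}$ meets a ring, so it equals $W_B$. Any other long white cluster equals $W$, and misses $B[2]$ unless it is $W_B$. Hence
$$f_B=\lambda(\omega^{W,B})\quad\text{whenever }z\subset B[1].$$

Let $(p,q)$ be a point of $r\mathbb Z^2$ nearest to $z$. If $(p,q)\notin B$, then $f_B=0$. If $(p,q)\in B$, the locality of $\lambda$ and $\mathsf M$ shows that $f_B$ depends on $B$ only through its intersection with the $r/4$-neighbourhood of $z$.

Fix the vertical side of $B$. The horizontal sides $[p,p+r]$ and $[p,p+2r]$ give equal terms with opposite signs. So do $[p-r,p]$ and $[p-2r,p]$. The vertical sides cancel in the same way.

Only $B=[p-r,p+r]\times[q-r,q+r]$ remains. For this square there is no forcing near $z$, so $f_B=\lambda(\omega^W)$. This equals 1, because $W$ is the only long white cluster of $\omega^W$ and $K$ is long. This proves (10).

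Combine (10) with (1), and average over $\beta$ and the forcing. We obtain
$$a_n(\partial K)=\sum_B\varepsilon_BZ_B(W,K),\qquad Z_B(W,K)=\mathbb E\sum_{K'\in\Pi(W,B),\ K'\subset K}a_n(\partial K').\tag{11}$$

### Step 4: comparing pieces with ordinary perimeters

For a weight $b$, put
$$G_b(\omega)=\Big(\sum_{\text{pieces }K'\text{ of }\omega}|b(\partial K')|\Big)^2,\qquad V_B(b)=\sum_{\text{long }\gamma\subset B[1]}\mu(\gamma)\,b(\gamma)^2 .$$

We first show that $\mathbb EG_b\le CV_B(b)$ under the uniform law. Let $X_\gamma$ be the maximal number of edge-disjoint black paths in $B[1]$ that avoid $\gamma$ and have diameter at least $4s$.

If $\gamma$ bounds a piece, the perimeter of each other piece shares at most one vertex with $\gamma$. So there are at most $1+X_\gamma$ pieces. Conditioning on $\gamma$ being a perimeter favours white off $\gamma$. By Harris and (C),
$$\mathbb E[X_\gamma\mid\gamma\text{ is a perimeter}]\le\mathbb EX_\gamma\le C.$$
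Cauchy–Schwarz over the pieces now gives $\mathbb EG_b\le CV_B(b)$.

The density bounds of Step 1 then give
$$\mathbb E\,G_b(\omega^{\varnothing,B})\le CV_B(b).\tag{12}$$
Let $w(W)$ be the probability that $W$ is a white cluster of $T_n$. We also claim that
$$\sum_{W\text{ large, meeting }B[5]}w(W)\,\mathbb E\,G_b(\omega^{W,B})\le C(\eta/\rho)^\alpha\,V_B(b).\tag{13}$$

To prove this, let $g(\omega)$ be the average of $G_b(\mathsf M_{Y_B}\omega)$ over the auxiliary randomness. It depends only on the colours in $B[6]$, and its uniform mean is at most $CV_B(b)$.

On $B[6]$, the law of $\omega^W$ is at most $C$ times the uniform law conditioned on $W$ being a cluster. Moreover, in $\omega^W$ every long white path in $B[6]$ lies in $W$. In any given colouring, at most one large cluster meeting $B[5]$ can contain every long white path in $B[6]$.

The left side of (13) is therefore at most $C\,\mathbb E[g\mathbf 1_E]$, where $E$ is the event that some large cluster meets $B[5]$. On $E$ there is a white path outside $B[6]$, running from near its boundary to distance $\rho n/4$ from $B$. The existence of this path is independent of $g$, so (B) gives (13).

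### Step 5: Taylor expansion

On the faces meeting $B[1]$, write
$$a_n=\frac{\psi(x_B/n)}{n}\,a+\frac r{n^2}\,\nabla\psi(x_B/n)\cdot b_B+c_B,\qquad b_B(e)=\frac{x_{t(e)}-x_B}{r}\,a(e).$$
The two components of $b_B$ are bounded weights, and $|c_B(e)|\le C\eta^2/n$.

By (9),
$$V_B(a)\le Cr^2N_{\ge s}(a)=o(n^2).$$
By (8), $V_B(b_B)\le Cr^2$ for each component, and $V_B(c_B)\le C\eta^6$. Hence, uniformly in $B$,
$$V_B(a_n)\le C\eta^4+o(1).\tag{14}$$

Applying (12) to each term also gives
$$z_B:=\mathbb E\sum_{K'\in\Pi(\varnothing,B)}a_n(\partial K')=(r/n)^2\,\nabla\psi(x_B/n)\cdot L_B+O(\eta^3)+o(1),\tag{15}$$
where
$$L_B=r^{-1}\,\mathbb E\sum_{K'\in\Pi(\varnothing,B)}b_B(\partial K'),\qquad |L_B|\le C|a|.$$
By translation invariance, $L_B$ depends only on $a$, $s$ and the shape of $B$. Let $L^{(s)}(a)$ be the sum of $\varepsilon_BL_B$ over the four shapes. The maps $L^{(s)}$ are linear and uniformly bounded. They do not depend on $D_n$, $\psi$, $U$ or $\rho$.

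### Step 6: summation

If $W$ misses $B[5]$, then $\Pi(W,B)=\Pi(\varnothing,B)$, and $B[1]$ lies in one block of $W$. In that case
$$Z_B(W,K)=z_B\,\mathbf 1\{x_B\in K\}.$$

Now take a uniform colouring of $T_n$. Let $\Theta$ be $\eta^2$ times the number of rectangles $B$ such that $B[5]$ meets a large white cluster. Then $\Theta\le C$, and (B) gives $\mathbb E\Theta\le C(\eta/\rho)^\alpha$.

Insert (15) into (11). The main terms form a Riemann sum over $K\cap r\mathbb Z^2$. The omitted rectangles, and the grid squares met by $\partial K$, are counted by $\Theta$. So every large perimeter $\partial K$, with white cluster $W$, satisfies
$$\Big|a_n(\partial K)-L^{(s)}(a)\cdot\!\int_{K/n}\!\nabla\psi\Big|\le C(\eta+\Theta)+o(1)+\sum_{B:\ W\text{ meets }B[5]}|Z_B(W,K)|.$$

Square this, sum over the large perimeters, and take expectations. By (C), the number of large perimeters has second moment at most $C_\rho$. So the first two terms contribute at most $C_\rho(\eta^2+\eta^{\alpha/2})+o(1)$.

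For the last term, use Cauchy–Schwarz over the $O(\eta^{-2})$ rectangles, together with
$$\sum_KZ_B(W,K)^2\le\mathbb E\,G_{a_n}(\omega^{W,B}).$$
By (13) and (14), its contribution is at most
$$C\eta^{-2}\cdot\eta^{-2}\,(\eta/\rho)^\alpha\,(\eta^4+o(1))=C(\eta/\rho)^\alpha+o(1).$$

Thus, with $L^{(s)}$ in place of $L$, the upper limit of the sum in the proposition tends to zero with $\eta$.

By a diagonal argument, choose $\mathcal S$ so that $L^{(\lfloor n/i\rfloor)}$ converges along $\mathcal S$ for every integer $i\ge1$, say to $L_i$. Let $L$ be a limit point of the $L_i$. Replacing $L^{(s)}$ by $L$ adds an error of at most $C_\rho|L^{(s)}(a)-L(a)|$ in $L^2(\mu_n)$. Taking $\eta=1/i$ along a sequence with $L_i\to L$ completes the proof. ∎

## 6. Proof of Theorem 1

### Compactness

Let $D_n$ approximate $\Omega$, and let $F_n$ be the observable of $D_n$. Regard it as a function on $D_n/n$, giving each point the value at an edge of a face that contains it.

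Suppose a face-connected set of edges of diameter $d$ contains an edge in $K_0$ and an edge outside $K_0$. Then it contains an edge of $\partial K_0$. The apex of that edge is joined to $A_0$ by a white path, and its endpoints are joined to $A_1$ and $A_2$ by black paths.

The three limiting arcs $I_0$, $I_1$ and $I_2\cup I_3$ have no common point. So one of these paths has diameter at least $cn$ in $D_n$. By (B), this event has probability at most $C(d/n)^\alpha$. The same argument applies to $K_1$ and $K_2$. It also compares an added edge $A_jv$ with a boundary edge at $v$.

By Radó's theorem [Po, Theorem 2.11], the normalized Riemann maps onto $D_n/n$ converge uniformly on the closed unit disc. Through these maps, the estimate above makes the $F_n$ asymptotically equicontinuous. Every subsequence therefore has a further subsequence converging uniformly to a continuous function $F$ on $\overline\Omega$.

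Recall that $\sum H_j=1$ and that $H_j$ vanishes on the edges at $A_j$. Hence $F$ takes values in the triangle with vertices $1,\tau,\tau^2$, and
$$F(I_0)\subset[\tau,\tau^2],\qquad F(I_1)\subset[\tau^2,1],\qquad F(I_2\cup I_3)\subset[1,\tau].\tag{16}$$
In particular, $F$ takes the three junctions of these arcs to the three vertices.

### Two limit formulas

Let $\ell$ be a real linear function. Its increments form a periodic weight $d\ell$. The sum $(d\ell)_n(\partial K_j)$ differs from $\oint_{\partial K_j/n}\psi\,d\ell$ by at most $Cn^{-2}$ times the number of edges of $\partial K_j$ in $nU$. By (B), that number has mean $o(n^2)$. So (3) and Stokes' formula give, along any subsequence with $F_n\to F$,
$$\langle(d\ell)_n,F_n\rangle\longrightarrow\int F\,d\psi\wedge d\ell .\tag{17}$$

The law of $\partial K_j$ is at most $8\mu_n$. If $\partial K_j$ meets $nU$, it is large. If it does not, both $a_n(\partial K_j)$ and $\int_{K_j/n}\nabla\psi$ vanish. So if the subsequence lies in $\mathcal S$, Proposition 8 gives
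$$\langle a_n,F_n\rangle\longrightarrow\int F\;L(a)\cdot\nabla\psi\qquad(a\in\mathcal P).\tag{18}$$

### The negligible weights

Fix one domain, an approximating sequence, and a limit $F$ along a subsequence of $\mathcal S$. Let $\mathcal N$ be the space of $a\in\mathcal P$ for which the limit in (18) vanishes for every $\psi$.

By (4), $\mathcal N$ is invariant under $R$. Since $F$ is not constant, (17) shows that $\mathcal N\ne\mathcal P$. As $1+R+R^2=0$, the quotient $\mathcal P/\mathcal N$ has real dimension at least two. But $\mathcal N$ contains $\ker L$, whose codimension is at most two. Therefore
$$\mathcal N=\ker L,\qquad R\mathcal N=\mathcal N,\qquad\dim_{\mathbb R}\mathcal P/\mathcal N=2 .$$

Let $a\in\mathcal N$. Proposition 8 gives $Q_n^\rho(R^ja)\to0$ along $\mathcal S$ for $j=0,1,2$. The lower bound in Lemma 7 then gives $\Delta(a)\int\psi^2\le C\rho^2$ for every small $\rho$. Hence $\Delta(a)\le0$.

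The deficit $\Delta(a)$ depends on neither the domain nor the subsequence. So the upper bound in Lemma 7 gives $Q_n^\rho(a)\to0$ for *every* approximating sequence, now along all integers. By the first inequality in (5),
$$\langle a_n,F_n\rangle\longrightarrow0\qquad\text{for all }a\in\mathcal N,\text{ in every domain.}\tag{19}$$

### The Cauchy–Riemann equation

Make $\mathcal P$ a complex vector space by letting $\tau$ act as $R$. By (4), the map $a\mapsto\langle a_n,F_n\rangle$ is complex-linear. The quotient $\mathcal P/\mathcal N$ has complex dimension one. So there are complex numbers $\zeta_1,\zeta_2$, not both zero, with
$$\zeta_1\cdot dx+\zeta_2\cdot dy\in\mathcal N .$$
Put $\Phi(x,y)=\zeta_1x+\zeta_2y$. By (17) and (19), every subsequential limit $F$, in every domain, satisfies
$$\int F\,d\psi\wedge d\Phi=0\qquad\text{for all }\psi\in C_c^\infty(\Omega).\tag{20}$$

Suppose $\Phi$ had real rank one. In a round disc, (20) would make $F$ constant on each chord parallel to $\ker\Phi$. Placing two of the three junctions at the ends of such a chord contradicts (16). So $\Phi$ is invertible. By Weyl's lemma, (20) says that $F\circ\Phi^{-1}$ is holomorphic.

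By (16), the boundary values of $F$ wind once counterclockwise around the triangle. The argument principle shows that $\Phi$ preserves orientation, and that $F\circ\Phi^{-1}$ is the conformal map onto the triangle with these boundary conditions. This determines $F$, so the whole sequence converges.

By (7), the value of $F_n$ at the edge from $A_2$ to the corner $I_2\cap I_3$ is $\pi(D_n)+(1-\pi(D_n))\tau$. Thus $\pi(D_n)$ converges to the fraction of the side $[1,\tau]$ occupied by $F(I_3)$. This is the stated formula.

Finally, return to the original coordinates, and suppose $T$ is invariant under a rotation of order at least three, with linear part $\sigma$. Applying the result to the rotated quads shows that $F$ is conformal in both coordinates $\Phi$ and $\Phi\circ\sigma$. So $\Phi\circ\sigma$ is a complex multiple of $\Phi$. The only linear forms with this property are the multiples of $x+iy$ and of $x-iy$. Since $\Phi$ preserves orientation, it is a multiple of $x+iy$. ∎
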